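# The uniform Turán densities of single 3-graphs below 4/27

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garbe, Král' and Lamaison proved that 1/27 is the uniform Turán density of a single 3-graph. We characterize all numbers below 4/27 with this property. They include an irrational number and infinitely many numbers between 1/27 and 0.0387, and they are dense in an interval below 1/16. We also confirm that the sufficient condition of Garbe, Král' and Lamaison for density 1/27 is not necessary. As a by-product, we obtain an interval of non-jumps below 3/8 for the ordinary Turán density of 3-graphs. The smallest previously known non-jump was 4/9.

## 1. Introduction

An $n$-vertex 3-graph is *$(d,\varepsilon)$-dense* if every vertex set $W$ spans at least $d\binom{|W|}{3}-\varepsilon n^3$ edges. The *uniform Turán density* $\pi_u(F)$ is the supremum of all $d$ such that, for every $\varepsilon>0$, there are arbitrarily large $F$-free $(d,\varepsilon)$-dense 3-graphs. Put
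$$\Pi=\{\pi_u(F): F\text{ is a single 3-graph with at least one edge}\}.$$

A *palette* $P$ is a set of ordered triples from a finite nonempty set $C(P)$ of colours. Its polynomial is $f_P(x)=\sum_{(a,b,c)\in P}x_ax_bx_c$. Its *Lagrangian* $\lambda(P)$ is the maximum of $f_P$ over probability vectors.

### Previous results

**Single 3-graphs.** Reiher, Rödl and Schacht [23] showed that $\Pi\cap(0,1/27)=\emptyset$. Garbe, Král' and Lamaison [9] showed that $1/27\in\Pi$, by giving a sufficient condition for $\pi_u(F)=1/27$ and examples satisfying it. They believed that their condition is not necessary, and they asked whether $\Pi$ has a gap just above $1/27$. A shorter proof that $1/27\in\Pi$ appears in [19].

Other known members of $\Pi$ include $4/81$ [15], $4/27$ [5], $1/4$ [10, 24], $8/27$ [8], $1/2$ [4, 13], and some sequences of larger rationals [17, 19]. To our knowledge, all previously known members are rational, and the only ones below $4/27$ are $0$, $1/27$ and $4/81$.

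**Families.** More is known when a family is forbidden. King, Piga, Sales and Schülke [14] realized every palette Lagrangian by a finite family. Li and Liu [18] showed that families give no other values below $4/27$. Liu and Pikhurko [21] showed that the values for finite families are dense in an interval. These results do not produce a single forbidden 3-graph.

**Ordinary Turán density.** Let $\Pi^{(3)}_\infty$ be the set of ordinary Turán densities of possibly infinite families of 3-graphs. A number $\alpha$ is a *non-jump* if every interval $(\alpha,\alpha+\delta)$ meets $\Pi^{(3)}_\infty$. Frankl and Rödl [7] proved that non-jumps exist. The smallest one known is $4/9$, due to Liu and Mubayi [20], and Li and Liu [18] proved that $[4/9,1]\subseteq\Pi^{(3)}_\infty$.

### New results

Let $S$ be the palette whose colours are the six ordered pairs $ij$ of distinct elements of $\{1,2,3\}$. Its triples are $(ij,ik,jk)$, one for each permutation $ijk$ of $123$.

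For a palette $P$, define the palette $P^*$ as follows. Its colours are the maps $x:C(S)\to C(P)$, and
$$(x,y,z)\in P^*\iff (x_{ij},y_{ik},z_{jk})\in P\ \text{ for all six permutations } ijk .$$

**Theorem 1.** A number $\alpha<4/27$ belongs to $\Pi$ if and only if $\alpha=\lambda(P^*)$ for some palette $P$.

The statement $1/27\in\Pi$ is the case where $P$ is one triple of distinct colours.

**Theorem 2.**

(a) There is a 3-graph with uniform Turán density $1/27$ that has neither of the two partitions required by the sufficient condition of [9].

(b) The irrational number $(63+5\sqrt5)/1922=0.03859\ldots$ belongs to $\Pi$. So does every term of a strictly increasing sequence with limit $(2\sqrt3-3)/12=0.03867\ldots$.

**Theorem 3.** The set $\Pi$ is dense in a nonempty open interval $I\subseteq(8/135,\,1/16)$.

**Theorem 4.** The set $\Pi^{(3)}_\infty$ contains a nonempty open subinterval of $(16/45,\,3/8)$. Every point of this subinterval is a non-jump for 3-graphs.

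We do not decide whether $\Pi$ has a gap above $1/27$. By Theorem 2(b), such a gap has length less than $0.0016$.

Some of our tools are borrowed from other areas. Minimum-closed relations and multiset powers come from the theory of constraint satisfaction [12, 16]. The last step of the proof of Theorem 3 adapts the classical argument that a sum of many Cantor sets contains an interval [6, 11]. Intervals of densities were first obtained from digit expansions in [21], by a different construction.

## 2. Tools

A 3-graph $F$ is *$P$-colourable* if there are a linear order of $V(F)$ and a colouring $\chi$ of the pairs of vertices such that $(\chi(uv),\chi(uw),\chi(vw))\in P$ for every edge $u<v<w$.

A *homomorphism* $Q\to P$ is a map of colours that sends triples to triples. If one exists, then $\lambda(Q)\le\lambda(P)$, and every $Q$-colourable 3-graph is $P$-colourable. The palette $\operatorname{rev}P$ is obtained by reversing every triple. Products of palettes are defined coordinatewise. Directly from the definitions,
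$$P\to P^*,\qquad\text{and}\qquad Q\times S\to P\iff Q\to P^*. \tag{1}$$

The *symmetrization* $Q^{(s)}$ has two colours $c,\bar c$ for each $c\in C(Q)$. For each $(x,y,z)\in Q$, it has the triples
$$(x,y,z),\ (\bar x,z,y),\ (y,x,\bar z),\ (\bar y,\bar z,x),\ (z,\bar x,\bar y),\ (\bar z,\bar y,\bar x).$$

We use three known theorems.

**Theorem A** (Lamaison [17]). $\pi_u(F)=\sup\{\lambda(P):F\text{ is not }P\text{-colourable}\}$.

**Theorem B** (Král', Kučerák, Lamaison and Tardos [15]). Let $Q_1,\dots,Q_r,P$ be palettes. Suppose that, for every $i$, the palette $Q_i\times\prod_{j\ne i}Q_j^{(s)}$ has no homomorphism to $P$ and none to $\operatorname{rev}P$. Then some 3-graph is $Q_i$-colourable for every $i$ but is not $P$-colourable.

**Theorem C** (Li and Liu [18]). If $\pi_u(F)<4/27$, then the supremum in Theorem A is attained.

Theorem C is needed only for the "only if" part of Theorem 1.

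A palette is *rainbow* if each of its triples has three distinct colours. A palette that is not rainbow has Lagrangian at least $4/27$. A palette *covers pairs* if every two colours lie in a common triple. The following observation is standard [7].

**Fact.** Every rainbow palette has an induced subpalette that covers pairs and has the same Lagrangian.

To see this, restrict to the support of an optimal weighting with minimum support. If two colours lay in no common triple, the polynomial would be affine under transfer of weight between them. One of them could then be removed from the support.

## 3. Proof of Theorem 1

**Lemma 5.** If $\pi_u(F)<4/27$ and $F$ is $P^*$-colourable, then $F$ is $P$-colourable.

*Proof.* The palettes $\{(a,b,a)\}$ and $\{(a,a,b)\}$ have Lagrangian $4/27$. By Theorem A, both colour $F$, with vertex orders $<_1$ and $<_2$ respectively.

Use the first colouring to orient the pairs: direct $u<_1v$ from $u$ to $v$ if its colour is $a$, and from $v$ to $u$ otherwise. Every edge of $F$ becomes a directed triangle. In each edge, label the vertices $1,2,3$ so that $1$ is the $<_2$-least vertex and $1\to2\to3\to1$.

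The labels of two vertices $u,v$ do not depend on which edge containing both is used:

- If $uv$ has colour $b$ in the second colouring, its tail has label 2 and its head has label 3.
- If $uv$ has colour $a$ in the second colouring, its $<_2$-smaller end has label 1. The orientation then determines the other label.

Let $\theta(u,v)\in C(S)$ be this ordered pair of labels. Choose it arbitrarily if $uv$ lies in no edge.

Now let $\chi$ be a $P^*$-colouring of $F$ with order $<$. Give each pair $u<v$ the colour $\chi(uv)_{\theta(u,v)}$. An edge $u<v<w$ with labels $i,j,k$ receives the triple $(\chi(uv)_{ij},\chi(uw)_{ik},\chi(vw)_{jk})$, which belongs to $P$. ∎

**Proposition 6.** If $\lambda(P^*)<4/27$, then there is a 3-graph $F$ that is not $P$-colourable and satisfies $\pi_u(F)=\lambda(P^*)$.

*Proof.* The palette $P^*$ is rainbow. Put $N=|C(P^*)|$. Let $Q_1,\dots,Q_r$ list, up to isomorphism, the palettes $Q$ with at most $3(N+1)^2$ colours such that neither $Q$ nor $\operatorname{rev}Q$ maps to $P^*$.

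Each $Q_j$ has a triple $(x,y,z)$. Sending $12,13,23,21,31,32$ to $x,y,z,\bar x,\bar y,\bar z$ gives a homomorphism $S\to Q_j^{(s)}$. Hence
$$Q_i\times S\to Q_i\times\prod_{j\neq i}Q_j^{(s)}.$$
Also $S\cong\operatorname{rev}S$, via $ij\mapsto ji$. So by (1), a homomorphism from the right-hand side to $P$ or to $\operatorname{rev}P$ would give $Q_i\to P^*$ or $\operatorname{rev}Q_i\to P^*$. Theorem B therefore yields a 3-graph $F$ that is $Q_i$-colourable for every $i$ but is not $P$-colourable.

We claim that every palette $R$ with $\lambda(R)>\lambda(P^*)$ contains some $Q_i$. If $R$ has a triple with a repeated colour, that triple is on the list. Otherwise, by the Fact, we may assume that $R$ covers pairs.

If $|C(R)|\le N$, then $R$ itself is on the list, because of its Lagrangian. If $|C(R)|>N$, choose $N+1$ colours and one triple through each pair of them. A homomorphism from this subpalette, or from its reverse, to a rainbow palette is injective on the $N+1$ chosen colours. So this subpalette is on the list, and the claim follows.

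Thus $F$ is $R$-colourable whenever $\lambda(R)>\lambda(P^*)$. Theorem A gives $\pi_u(F)\le\lambda(P^*)<4/27$. By Lemma 5, $F$ is not $P^*$-colourable, so also $\pi_u(F)\ge\lambda(P^*)$. ∎

*Proof of Theorem 1.* The "if" part is Proposition 6. Conversely, let $\alpha=\pi_u(F)<4/27$. Theorem C gives a palette $P$ with $\lambda(P)=\alpha$ that does not colour $F$. By Lemma 5, $P^*$ does not colour $F$ either. Hence $\alpha=\lambda(P)\le\lambda(P^*)\le\pi_u(F)=\alpha$. ∎

## 4. Tame palettes

To apply Theorem 1, we construct palettes with $\lambda(P^*)=\lambda(P)$.

Call $P$ *increasing* if its colours are linearly ordered and $a<b<c$ for every $(a,b,c)\in P$. The *multiset power* $P^{[n]}$ has as colours the $n$-element multisets of colours of $P$. Its triples are
$$(\{a_1,\dots,a_n\},\{b_1,\dots,b_n\},\{c_1,\dots,c_n\}),\qquad\text{where all }(a_i,b_i,c_i)\in P.$$
We call this triple the *sum* of the triples $(a_i,b_i,c_i)$. If $P$ is increasing, then $P^{[n]}$ is rainbow, since the minima of the three multisets strictly increase.

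Call $P$ *tame* if it is increasing and $\lambda(P^{[n]})\le\lambda(P)$ for all $n\ge1$. Sending a colour of $P^*$ to the multiset of its six values gives $P^*\to P^{[6]}$. Therefore a tame palette satisfies $\lambda(P^*)=\lambda(P)$, and
$$P\text{ tame and }\lambda(P)<4/27\ \Longrightarrow\ \lambda(P)\in\Pi. \tag{2}$$

A palette with ordered colours is *min-closed* if the coordinatewise minimum of any two of its triples is again one of its triples. **Every increasing min-closed palette is tame**, because taking the minimum of a multiset is a homomorphism $P^{[n]}\to P$.

### Proof of Theorem 2

(a) Let $P=\{(1,2,3),(2,3,4),(3,4,5)\}$. This palette is increasing and min-closed. Since $f_P\le(x_1+x_4)(x_2+x_5)x_3$, its Lagrangian is $1/27$. Proposition 6 gives a 3-graph $F$ with $\pi_u(F)=1/27$ that is not $P$-colourable.

We recall the condition of [9]. In an edge $u<v<w$, the pairs $uv,uw,vw$ are called *left*, *top* and *right*. An order is *vanishing* if no pair has two different roles. The condition requires two partitions of the edges into subgraphs $F_1,F_2$, each with an order that is vanishing for both parts. In the first partition, every pair shared by the parts is right in $F_1$ and left in $F_2$. In the second, every shared pair is top in $F_1$ and left in $F_2$.

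Given a partition of the first kind, colour the edges of $F_1$ by $(1,2,3)$ and those of $F_2$ by $(3,4,5)$. Given one of the second kind, use $(1,2,3)$ and $(2,3,4)$. Either gives a $P$-colouring, so $F$ has neither partition.

(b) For $j\ge1$, take the colours $1,\dots,2j+1$ and all triples $(2i-1,2i,y)$ with $y>2i$. This palette is increasing and min-closed. Its Lagrangian $\mu_j$ satisfies
$$\mu_1=\tfrac1{27},\qquad \mu_{j+1}=\psi(\mu_j),\qquad\text{where}\quad \psi(\mu)=\max_{0\le x\le1}\Big(\tfrac14x(1-x)^2+\mu x^3\Big).$$
For $\mu=1/27$, the maximum is at $x=(18-3\sqrt5)/31$, which gives $\mu_2=(63+5\sqrt5)/1922$. (The underlying 3-graph appears in [1].) Put
$$\mu_\infty=\max_{0\le x<1}\frac{x(1-x)^2}{4(1-x^3)}=\frac{2\sqrt3-3}{12}.$$
The function $\psi$ is continuous, and $\mu<\psi(\mu)<\mu_\infty$ whenever $0\le\mu<\mu_\infty$. Thus $\mu_j$ increases strictly to $\mu_\infty$. By (2), every $\mu_j$ lies in $\Pi$. ∎

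### An operation preserving tameness

Write $e_2$ for the second elementary symmetric polynomial. For palettes $A$ and $B$, form $A\star B$ from their disjoint union by adding four *middle* colours $m_1,\dots,m_4$ and the *connecting* triples
$$(a,m_i,m_j)\ \ (i<j),\qquad (a,m_i,b),\qquad\text{for all } a\in C(A),\ b\in C(B).$$
Then $\lambda(A\star B)=\varphi(\lambda(A),\lambda(B))$, where
$$\varphi(\alpha,\beta)=\max\big\{p\,e_2(y_1,y_2,y_3,y_4,q)+\alpha p^3+\beta q^3\big\}, \tag{3}$$
and the maximum is over probability vectors $(p,y_1,\dots,y_4,q)$. The function $\varphi$ is continuous, nondecreasing in each variable, and at least $\max(\alpha,\beta)$.

**Lemma 7.** If $A$ and $B$ are tame, then so is $A\star B$.

*Proof.* The order $C(A)<m_1<\dots<m_4<C(B)$ makes $A\star B$ increasing. By the Fact, it suffices to show that $\lambda(Q)\le\lambda(A\star B)$ for every subpalette $Q$ of $(A\star B)^{[n]}$ that covers pairs.

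The *type* of a multiset lists its numbers of $A$-colours, middle colours and $B$-colours. Consider a triple of $Q$ that is a sum of $a$ triples of $A$, $j$ connecting triples and $b$ triples of $B$. Its entries have types
$$(a+j,0,b),\qquad(a,j,b),\qquad(a,j',b+j-j')$$
for some $0\le j'\le j$. Call the triple *inner* if $j=0$, and *outer* otherwise.

Suppose all triples of $Q$ are inner. Then all colours have the same type $(a,0,b)$. Taking $A$-parts if $a>0$, or $B$-parts otherwise, maps $Q$ to a multiset power of $A$ or $B$. This gives the required bound.

Now suppose there is an outer triple. Let $Y$ be the set of colours of $Q$ that contain a middle colour. Any two members of $Y$ are the second and third entries of an outer triple. So all members of $Y$ have the same number $a$ of $A$-colours, and $a<n$. Let $Z$ be the set of colours of type $(a,0,n-a)$, and let $X$ be the set of remaining colours.

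Every outer triple lies in $X\times Y\times(Y\cup Z)$. Every inner triple lies inside $X$ or inside $Z$. Two members of $X$ can be covered only by an inner triple, so all members of $X$ have the same type $(a',0,n-a')$, with $a'>a$.

Map each member of $X$ to its $A$-part, each member of $Z$ to its $B$-part, and each member of $Y$ to its least middle colour. If $(x,y,z)$ is outer and $z\in Y$, then the least middle colour of $y$ precedes that of $z$. So this map is a homomorphism $Q\to A^{[a']}\star B^{[n-a]}$. Hence $\lambda(Q)\le\varphi(\lambda(A),\lambda(B))$. ∎

## 5. Chain palettes

We next build tame palettes whose optimal weights decay geometrically along a chain. A change far down the chain then has a small but positive effect on the Lagrangian, and we can estimate that effect up to a constant factor.

For a finite word $w$ of positive integers, we define an increasing palette $P_w$. Its least colour is the *root*, and its other colours form the *tail*.

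- For the empty word, $P_\emptyset$ has two colours and no triples.
- To form $P_{kw}$, put a new root $r$, followed by $k-1$ new *leaves*, before all colours of $P_w$. Add the triples $(r,y,y')$ in which $y$ is a new leaf or the old root, and $y'>y$.

The coordinatewise minimum of a new triple and any triple is a new triple. By induction, $P_w$ is min-closed, and hence tame.

Let $V_w(v,t)$ be the maximum of $f_{P_w}$ over nonnegative weightings with root weight $v$ and total tail weight $t$. It is homogeneous of degree three. Put $g_w(s)=V_w(s,1)$.

Let $\Delta_k$ be the simplex of probability vectors $x=(z_1,\dots,z_{k-1},v,t)$. On it, put $E(x)=e_2(x)=(1-|x|^2)/2$, where $|\cdot|$ is the Euclidean norm. Then
$$g_{kw}(s)=\max_{x\in\Delta_k}G_{k,w,s}(x),\qquad\text{where}\quad G_{k,w,s}(x)=sE(x)+V_w(v,t). \tag{4}$$
In particular, appending or increasing a letter of $w$ does not decrease $V_w$ or $\lambda(P_w)$.

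Let $\mathcal W$ be the set of finite words over $\{1,2\}$. All decimal constants below are exact.

### 5.1. Bounds on the Lagrangians

**Lemma 8.** For every $w\in\mathcal W$,
$$\lambda(P_w)\le\lambda(P_{1w})<\tfrac8{135}\le\lambda(P_{4w})\le\tfrac4{65}.$$
In every optimal weighting of $P_{4w}$, the root weight lies in $(1/5,4/5)$.

*Proof.* Let $m\in\{1,2,3\}$, and suppose that $\lambda:=\lambda(P_{(m+1)w})>\lambda(P_{1w})$. In an optimal weighting, the root then has weight $u>0$, and the $m$ new leaves have positive total weight. By optimality, these leaves all have the same weight $z>0$.

Let $y$ be the total weight on $P_w$, and put $D=(m-1)z+y$. At an optimum, the partial derivative at every colour of positive weight equals $3\lambda$. Applying this to a leaf and to the root gives
$$3\lambda=uD\le\tbinom m2z^2+mzy+\tfrac14y^2,\qquad u+mz+y=1 .$$
In each case we derive a linear inequality in $u$ and $D$, and then apply AM–GM.

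- For $m=1$, we have $u\le z+y/4$. Hence $1\ge2u+\frac34D$, and $uD\le\frac16$.
- For $m=2$, we have $uD\le D^2-\frac34y^2\le D(\frac{73}{48}D-\frac54y)$, using $(y-\frac56D)^2\ge0$. Hence $1=u+2D-y\ge\frac95u+\frac{47}{60}D$, and $uD\le\frac{25}{141}$.
- For $m=3$, we have $uD\le\frac34D^2-\frac12y^2\le D(\frac{33}{32}D-\frac34y)$, using $(y-\frac34D)^2\ge0$. Hence $1=u+\frac12(3D-y)\ge\frac53u+\frac{13}{16}D$, and $uD\le\frac{12}{65}$.

The palettes $P_{1mw}$ and $P_{(m+1)w}$ have the same polynomial up to renaming variables: the root of the former plays the role of a leaf of the latter. Starting from $\lambda(P_1)=1/27$, induction on the length of $w$ gives $\lambda(P_{1w})\le\frac{25}{423}<\frac8{135}$ for all $w\in\mathcal W$.

In $P_{4w}$, give the root weight $1/3$. Give weight $2/15$ to each new leaf, to the old root, and to the old tail. This shows that $\lambda(P_{4w})\ge8/135$. So the case $m=3$ applies, and $\lambda(P_{4w})\le4/65$. Finally, $u(1-u)\ge uD\ge8/45>4/25$, so $1/5<u<4/5$. ∎

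Fix $w\in\mathcal W$ and the relative weights within the tail of $P_w$. Then $f_{P_w}$ has the form $cvt^2+bt^3$. Let $M_w$ be the compact set of pairs $(c,b)$ that arise in this way, so that
$$V_w(v,t)=\max_{(c,b)\in M_w}(cvt^2+bt^3).$$
The coefficient $c$ is zero or a value of $E$ on $\Delta_1$ or $\Delta_2$, and $b\le\lambda(P_w)$. Therefore
$$0\le c\le\tfrac13,\qquad 0\le b\le0.06. \tag{5}$$

### 5.2. Location of the maximizers

Write $\rho(x)=v/t$ and $J=[0.7,1]$. Define the convex sets
$$D_1=\{x\in\Delta_1:0.7t\le v\le t\},$$
$$D_2=\{x\in\Delta_2:0.7t\le v\le t\le0.46,\ \ 0.2\le z_1\le v\}.$$

**Lemma 9.** Let $k\ge1$, $w\in\mathcal W$ and $s>0$, and let $x$ maximize $G_{k,w,s}$. Then $t\ge1/(k+1)$ and $\rho\le1$. Moreover,
$$s\ge0.25\Rightarrow\rho\ge0.5,\qquad s\ge0.5\Rightarrow\rho\ge0.65,\qquad s\ge0.65\Rightarrow\rho\ge0.7 .$$
If $s\in J$ and $k\in\{1,2\}$, then $x\in D_k$.

*Proof.* For some $(c,b)\in M_w$, the point $x$ maximizes $s(1-|x|^2)/2+cvt^2+bt^3$ on $\Delta_k$. The partial derivatives with respect to $z_j$, $v$ and $t$ are
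$$-sz_j,\qquad -sv+ct^2,\qquad -st+2cvt+3bt^2 .$$
Every positive coordinate must have a largest partial derivative. This rules out $z_j>v$ and $v>t$. So $z_j\le v\le t$, and $t\ge1/(k+1)$. The same condition gives
$$s(v-z_j)\le t^2/3,\qquad s(1-\rho)\le t\big(c(2\rho-1)+3b\big).$$
Using (5) and $t(1+\rho)\le1$, we obtain
$$s(1-\rho^2)\le0.18+\tfrac13\max(2\rho-1,0).$$
This inequality fails at $(s,\rho)=(0.25,0.5)$, $(0.5,0.65)$ and $(0.65,0.7)$. By monotonicity, the three implications follow.

The last assertion is now clear for $k=1$. For $k=2$, we have $z_1\ge0.7t-t^2/2.1$. Hence $1\ge2.4t-t^2/2.1$, which gives $t\le0.46$. If $t\le0.4$, then $z_1\ge1-2t\ge0.2$. If $t\ge0.4$, then $z_1\ge0.7t-t^2/2.1>0.2$. ∎

We record some bounds on these sets. On $D_1$ we have $1/2\le t\le10/17$, and on $D_2$ we have $1/3\le t\le0.46$. In particular, $t^3\le1/4$ on both.

Each $D_k$ lies within distance $0.2$ of the barycentre of $\Delta_k$. For $D_2$, this holds because $\frac13-z_1$ and $t-\frac13$ both lie in $[0,\frac2{15}]$, so the squared distance is at most $2(\frac2{15})^2$. Also $|\nabla\rho|\le\sqrt2/t<5$ on both sets. Hence, for $x,x'\in D_k$,
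$$|E(x)-E(x')|\le0.2|x-x'|,\qquad|\rho(x)-\rho(x')|\le5|x-x'|. \tag{6}$$

Write $\|\cdot\|$ for the supremum norm on $J$. By (4) and Lemma 9,
$$\|g_{kw}-g_{kw'}\|\le\tfrac14\|g_w-g_{w'}\|\qquad(k\in\{1,2\},\ w,w'\in\mathcal W). \tag{7}$$

### 5.3. Stability of the maximizers

Put $\kappa_1=0.175$ and $\kappa_2=0.1$.

**Lemma 10.** The following hold for every $w\in\mathcal W$.

(a) For each $s_0\in J$, there is $(c,b)\in M_w$ such that $g_w(s)\le cs+b+0.1(s-s_0)^2$ for all $s\in J$.

(b) Let $k\in\{1,2\}$ and $s\in J$, and let $x_0$ maximize $G=G_{k,w,s}$. Then $G(x)\le G(x_0)-\kappa_k|x-x_0|^2$ for all $x\in D_k$.

*Proof.* Statement (a) holds for the empty word, since $g_\emptyset=0$. We show that (a) for $w$ implies (b) for $w$, and that (b) for $w$ implies (a) for $1w$ and $2w$.

Assume (a), and apply it at $\rho_0=\rho(x_0)\in J$. Put $H(x)=sE(x)+cvt^2+bt^3$. Then $H\le G$ on $\Delta_k$, while on $D_k$,
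$$G(x)\le H(x)+0.1\,t(v-\rho_0t)^2\le H(x)+0.2\,t|x-x_0|^2. \tag{8}$$
In particular, $H(x_0)=G(x_0)$, and $x_0$ maximizes $H$.

Let $h$ be a direction whose coordinates sum to zero. On $D_k$, the second derivative of $cvt^2+bt^3$ in direction $h$ is
$$4ct\,h_vh_t+(2cv+6bt)h_t^2\ \le\ 2ct(2h_vh_t+h_t^2)+6bt\,h_t^2 .$$
For $k=1$ we have $h_v=-h_t$, so this is at most $0.18\,t|h|^2$. For $k=2$ we have $|h|^2=2(h_v^2+h_vh_t+h_t^2)$, which gives
$$2h_vh_t+h_t^2\le0.6|h|^2,\qquad h_t^2\le\tfrac23|h|^2 .$$
So for $k=2$ the second derivative is at most $0.64\,t|h|^2$.

The second derivative of $sE$ is at most $-0.7|h|^2$. We apply Taylor's theorem to $H$ on the segment from $x_0$ to $x$, and then use (8). This proves (b), because
$$\tfrac12\big(0.7-0.18\cdot\tfrac{10}{17}\big)-0.2\cdot\tfrac{10}{17}>0.175,\qquad \tfrac12(0.7-0.64\cdot0.46)-0.2\cdot0.46>0.1 .$$

Now assume (b). Let $x_0$ maximize $G_{k,w,s_0}$, with last coordinates $v_0,t_0$. Put $(c,b)=(E(x_0),V_w(v_0,t_0))$, which belongs to $M_{kw}$. For $s\in J$, let $x\in D_k$ maximize $G_{k,w,s}$, and put $d=|x-x_0|$. By (b) and (6),
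$$\begin{aligned}g_{kw}(s)&=G_{k,w,s_0}(x)+(s-s_0)E(x)\\&\le cs+b-0.1d^2+0.2|s-s_0|d\\&\le cs+b+0.1(s-s_0)^2 .\end{aligned}$$
This is (a) for $kw$. ∎

**Lemma 11.** Let $k\in\{1,2\}$, $w,w'\in\mathcal W$ and $s,s'\in J$. Let $x$ maximize $G_{k,w,s}$, and let $x'$ maximize $G_{k,w',s'}$. Put $\varepsilon=\|g_w-g_{w'}\|$, $L_1=3/4$ and $L_2=5$. Then
$$|x-x'|\le|s-s'|+2\sqrt\varepsilon,\qquad|\rho(x)-\rho(x')|\le L_k|s-s'|+10\sqrt\varepsilon .$$

*Proof.* Adding the two inequalities from Lemma 10(b), and using $t^3\le1/4$ on $D_k$, gives
$$2\kappa_k|x-x'|^2\le|s-s'|\,|E(x)-E(x')|+\varepsilon/2. \tag{9}$$
Together with (6), this proves the first inequality. It also proves the second when $k=2$.

For $k=1$, inequality (9) reads
$$0.7|t-t'|^2\le|s-s'|\,|t-t'|(t+t'-1)+\varepsilon/2 .$$
Hence $|t-t'|\le|s-s'|(t+t'-1)/0.7+\sqrt\varepsilon$. Now use $tt'\ge1/4$ and
$$|\rho(x)-\rho(x')|=\frac{|t-t'|}{tt'},\qquad\frac{t+t'-1}{tt'}=1-\rho(x)\rho(x')\le0.51 .$$
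Since $0.51/0.7<3/4$, the second inequality follows. ∎

### 5.4. A nested system of intervals

For a finite binary word $\sigma$, let $W(\sigma)\in\mathcal W$ be obtained by the substitutions
$$0\mapsto1111111,\qquad1\mapsto2111111 .$$
Put $\ell(\sigma)=\lambda(P_{411W(\sigma)})$. For an infinite binary sequence $\omega$, put
$$\mu(\omega)=\lim_{n\to\infty}\ell(\omega_1\dots\omega_n).$$
This limit exists by monotonicity, and it is nondecreasing in each digit. By Lemma 8, the set $K$ of all values $\mu(\omega)$ lies in $[8/135,4/65]$. Define
$$I(\sigma)=[\mu(\sigma000\dots),\ \mu(\sigma111\dots)].$$
The intervals $I(\sigma0)$ and $I(\sigma1)$ lie in $I(\sigma)$. They contain its left and right endpoint, respectively.

**Proposition 12.** Every $I(\sigma)$ has positive length, and these lengths tend to zero as the length of $\sigma$ tends to infinity. There is $\eta\in(0,1)$ such that $|I(\sigma d)|\ge\eta|I(\sigma)|$ for all $\sigma$ and all $d\in\{0,1\}$.

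*Proof.* All implicit constants in this proof are absolute.

Write $W(\sigma)=k_1\dots k_n$. Take any $w\in\mathcal W$ and any optimal weighting of $P_{411k_1\dots k_nw}$. For $0\le i\le n$, let $T_i$ be the tail weight of the subpalette $P_{k_{i+1}\dots k_nw}$, and let $s_iT_i$ be its root weight.

At each letter, the normalized weights form a maximizer in (4), since otherwise the weighting could be improved. By Lemma 8, the whole palette has tail weight greater than $1/5$, and its ratio of root weight to tail weight is greater than $1/4$. Applying Lemma 9 to the letters $4,1,1$ gives $s_0\in J$ and $T_0\ge1/100$.

Continuing with Lemma 9, we obtain maximizers $x_i\in D_{k_i}$ for $1\le i\le n$. Writing $t_i$ for the last coordinate of $x_i$, we have
$$s_i=\rho(x_i)\in J,\qquad T_i=t_iT_{i-1},\qquad\tfrac13\le t_i\le\tfrac{10}{17}. \tag{10}$$

*Step 1: up to a constant factor, $T_n$ depends only on $\sigma$.* Take a second word $w'\in\mathcal W$ and a corresponding optimal weighting, and mark its quantities with primes. Since $0\le g_w,g_{w'}\le1$ on $J$, inequality (7) gives
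$$\|g_{k_{i+1}\dots k_nw}-g_{k_{i+1}\dots k_nw'}\|\le4^{i-n}.$$
Put $d_i=|s_i-s_i'|$. Lemma 11 gives
$$d_i\le L_{k_i}d_{i-1}+10\cdot2^{i-n},\qquad|t_i-t_i'|\le d_{i-1}+2\cdot2^{i-n}.$$
Any seven consecutive factors $L_{k_i}$ have product at most $5(3/4)^6<0.9$. So products of consecutive factors decay exponentially in their length. Iterating the first inequality and summing gives
$$\sum_i d_i=O\Big(d_0+\sum_{i\le n}2^{i-n}\Big)=O(1).$$
Thus $\sum_i|t_i-t_i'|=O(1)$. By (10) and the bounds on $T_0$ and $T_0'$, we conclude that $T_n=\Theta(T_n')$.

*Step 2: $|I(\sigma)|=\Theta(T_n^3)$.* We first check that, for every $w\in\mathcal W$ and $s\in J$,
$$g_{2w}(s)\ge g_{1w}(s)+0.01. \tag{11}$$
Let $(v,t)\in D_1$ maximize $G_{1,w,s}$, and let $(c,b)\in M_w$ attain $V_w(v,t)$. Evaluating $G_{2,w,s}$ at $(0.1,\,v-0.1,\,t)$ gains at least
$$0.1\big(s(v-0.1)-ct^2\big)\ge0.1\Big(0.7\big(\tfrac7{17}-0.1\big)-\tfrac13\big(\tfrac{10}{17}\big)^2\Big)>0.01 .$$

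Now take $w=W(0^N)$ and $w'=W(1^N)$ with $N\ge1$. By (11) and monotonicity, $0.01\le g_{w'}-g_w\le1$ on $J$. In either optimal weighting, replace the final subpalette by the other one, keeping its root weight and total tail weight. This gives
$$0.01\,T_n^3\le\ell(\sigma1^N)-\ell(\sigma0^N)\le(T_n')^3 .$$
Let $N\to\infty$ and use Step 1. We obtain $|I(\sigma)|=\Theta(T_n^3)$, where $T_n$ may be computed from any $w\in\mathcal W$ and any optimal weighting.

*Step 3: conclusion.* The first two assertions follow from Step 2 and (10). For the last, use one optimal weighting of $P_{411W(\sigma d)}$ to estimate both $|I(\sigma)|$ and $|I(\sigma d)|$. By (10), the two tail weights differ by a factor of at most $3^7$. ∎

## 6. Proofs of Theorems 3 and 4

We now combine many chain palettes by the operation $\star$. We need three properties of the function $\varphi$ from (3).

**Lemma 13.**

(a) If $0\le\mu\le4/65$, then $\varphi(\mu,\mu)>\mu$.

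(b) $\varphi(1/16,1/16)\le1/16$.

(c) Suppose $\alpha,\beta>0$ and $\varphi(\alpha,\beta)>\max(\alpha,\beta)$. Then, near $(\alpha,\beta)$, the difference quotients of $\varphi$ in each variable are bounded below by a positive constant.

*Proof.* (a) Take $p=1/3$ and $y_i=q=2/15$. This gives $\varphi(\mu,\mu)\ge(200+133\mu)/3375$, which exceeds $\mu$ when $\mu\le4/65$.

(b) Put $r=1-p$ and write $q=\theta r$ with $0\le\theta\le1$. Equalizing the $y_i$ gives
$$16p\,e_2(y_1,\dots,y_4,q)\le pr^2\big(6.4-10(\theta-0.2)^2\big).$$
By AM–GM,
$$1-p^3-q^3=3pr^2+3p^2r+(1-\theta^3)r^3\ge pr^2\Big(3+2\sqrt{3(1-\theta^3)}\Big).$$
It therefore suffices to prove that
$$3.4-10(\theta-0.2)^2\le2\sqrt{3(1-\theta^3)}.$$
For $\theta\le0.3$, the right side exceeds $3.4$. On $[0.3,1]$, the function $(\theta-0.2)^2/\theta^3$ first increases and then decreases, and it exceeds $0.34$ at both endpoints. On that interval the left side is therefore at most $3.4(1-\theta^3)$, which is at most the right side.

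(c) Every maximizer in (3) has $p>0$ and some $y_i>0$, since otherwise its value is at most $\max(\alpha,\beta)$. It also has $q>0$, since otherwise moving half of $y_i$ to $q$ would increase the value.

By compactness, there is $\varepsilon>0$ such that $p,q\ge\varepsilon$ for all maximizers at all nearby parameters. The difference quotients there are at least $\varepsilon^3$. ∎

**Proposition 14.** The Lagrangians of tame palettes are dense in a nonempty open subinterval of $(8/135,1/16)$.

*Proof.* Take $\eta$ from Proposition 12, and fix $m$ with $(m-1)\eta\ge2$. Define
$$\Phi_1(\xi_1)=\xi_1,\qquad\Phi_{j+1}(\xi_1,\dots,\xi_{j+1})=\varphi\big(\xi_{j+1},\Phi_j(\xi_1,\dots,\xi_j)\big),\qquad\Phi=\Phi_m .$$
By Lemma 7 and continuity, every point of $\Phi(K^m)$ is a limit of Lagrangians of tame palettes. By Lemma 13(b), $\Phi(K^m)\subseteq[8/135,1/16]$. It suffices to show that the closure of $\Phi(K^m)$ contains a nondegenerate interval.

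*Choosing a neighbourhood.* Fix $\mu\in K$, and put $\nu_j=\Phi_j(\mu,\dots,\mu)$. Lemma 13(a) gives $\nu_2>\nu_1=\mu$. If $\nu_{j+1}>\nu_j\ge\mu$, then Lemma 13(c) applies at $(\mu,\nu_j)$, and together with monotonicity it gives $\nu_{j+2}>\nu_{j+1}$. So Lemma 13(c) applies at every point $(\mu,\nu_j)$.

Consequently, on some open cube $U^m$ around $(\mu,\dots,\mu)$, the difference quotients of $\Phi$ in every variable are bounded below by a positive constant.

The function $\Phi$ is semialgebraic. It is therefore continuously differentiable outside the zero set of some nonzero polynomial [2]. By Proposition 12, the set $K\cap U$ is infinite, so this polynomial does not vanish on all of $(K\cap U)^m$. Hence there are a point $\xi\in K^m$ and constants $a_1,\dots,a_m>0$ such that
$$a_i\le\partial_i\Phi\le2a_i\qquad(1\le i\le m) \tag{12}$$
throughout a neighbourhood of $\xi$.

*Choosing a box.* For a box $B=\prod_iI(\sigma_i)$, call $a_i|I(\sigma_i)|$ its $i$-th *size*. Call $B$ *balanced* if every size is at least $\eta$ times the largest size.

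Write $\xi_i=\mu(\omega^i)$. For small $\delta>0$, let $\sigma_i$ be the shortest prefix of $\omega^i$ with $a_i|I(\sigma_i)|\le\delta$. By Proposition 12, all sizes then lie in $[\eta\delta,\delta]$. We thus obtain a balanced box $B^0$ on which (12) holds. Its image $\Phi(B^0)$ is a nondegenerate interval.

*Subdividing.* Let $B\subseteq B^0$ be balanced, and suppose its largest size $h$ is in coordinate $j$. Let $B_0$ and $B_1$ be obtained by replacing $\sigma_j$ with $\sigma_j0$ and $\sigma_j1$. By Proposition 12, both boxes are balanced.

The box $B_0$ contains the least corner of $B$, and $B_1$ contains the greatest corner. Moreover, (12) gives
$$\max\Phi(B_0)\ge\min\Phi(B)+(m-1)\eta h\ge\min\Phi(B)+2h\ge\min\Phi(B_1).$$
The image of a box is an interval, so $\Phi(B)=\Phi(B_0)\cup\Phi(B_1)$.

Given $\alpha\in\Phi(B^0)$, we can therefore subdivide indefinitely, always keeping a balanced box whose image contains $\alpha$. Some coordinate is subdivided infinitely often, so its size tends to zero. Since the boxes are balanced, all sizes tend to zero. The corners of these boxes lie in $K^m$, so $\alpha$ lies in the closure of $\Phi(K^m)$. ∎

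*Proof of Theorem 3.* Combine Proposition 14 with (2), noting that $1/16<4/27$. ∎

*Proof of Theorem 4.* A tame palette $P$ is increasing, so $f_P$ is the edge polynomial of an ordinary 3-graph on $C(P)$. Thus $6\lambda(P)$ is the normalized Lagrangian of a 3-graph. Such numbers belong to $\Pi^{(3)}_\infty$ [3], and $\Pi^{(3)}_\infty$ is closed [22]. By Proposition 14, $\Pi^{(3)}_\infty$ contains a nonempty open subinterval of $(16/45,3/8)$. Every point of that subinterval is a non-jump by definition. ∎
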